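\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\genus}{genus}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\cL{\mathcal{L}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\tB{\widetilde{B}}
\newcommand\tb{\tilde{b}}
\newcommand\tD{\widetilde{D}}

\title[Pseudo-algebraically hyperbolic threefolds]{Pseudo-algebraically hyperbolic threefolds are of general type}
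\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geometric Lang-Vojta conjecture says that a projective variety is of general type precisely when it is algebraically hyperbolic modulo a proper closed subset. We prove the implication from hyperbolicity to general type for all projective threefolds. In fact, on a threefold which is not of general type, we construct curves of arbitrarily large degree $d$ and genus $O((\log d)^2)$ which do not lie in a given proper closed subset. The essential case is that of a possibly singular Calabi-Yau threefold. There we lift inseparable maps from characteristic $p$, after isolating them by means of rigid configurations of linear sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The conjectures of Lang and Vojta tie the birational type of a projective variety to the curves it contains. One half says that, on a variety of general type, the degree of a curve is bounded linearly by its genus, unless the curve lies in an exceptional subset. The other half says that no other variety has this property. Javanpeykar and Xie \cite{JX} gave evidence for the second half, by showing that varieties with such a bound share several finiteness properties with varieties of general type. In this paper we prove the second half itself in dimension three.

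\subsection{The geometric Lang-Vojta conjecture}
Let $k$ be an algebraically closed field of characteristic zero, let $X$ be a projective variety over $k$, and let $L$ be an ample line bundle on $X$. Following \cite{Demailly, vBJK, JX}, we call $X$ \emph{pseudo-algebraically hyperbolic} if there are a proper closed subset $\Delta\subsetneq X$ and a real number $\alpha$ such that
\[
\deg_C f^\ast L\leq \alpha\cdot\genus(C)
\]
whenever $C$ is a smooth projective connected curve and $f\colon C\to X$ is a morphism with $f(C)\not\subset\Delta$. We use the form of the conjecture given in \cite[Conjecture~1.10]{JX}; see \cite{Lang} for its origins.

\begin{conjecture}[Lang-Vojta]\label{conj}
For a projective integral variety over $k$, being of general type is equivalent to being pseudo-algebraically hyperbolic.
\end{conjecture}

\begin{theorem}[Main Result, I]\label{thm:I}
If $X$ is a pseudo-algebraically hyperbolic projective integral variety over $k$ of dimension at most three, then $X$ is of general type.
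\end{theorem}

Thus every finiteness theorem for varieties of general type applies to such a threefold. For instance, a fixed variety admits only finitely many dominant rational maps to $X$, whereas \cite[Theorem~1.11]{JX} treats surjective morphisms.

\subsection{Curves of small genus}
Theorem \ref{thm:I} asks for the construction of curves. A surface which is not of general type is covered by images of abelian varieties, and these provide the curves. In dimension three, the minimal model program leaves the case of a Calabi-Yau threefold with terminal singularities. Such a threefold is not known, in general, to contain a single rational or elliptic curve, and we need a Zariski dense supply of curves. We prove that the degree can be almost exponentially large in the genus.

\begin{theorem}[Main Result, II]\label{thm:II}
Let $X$ be a projective integral variety over $k$ of dimension at most three which is not of general type. Let $L$ be ample and let $\Delta\subsetneq X$ be closed. Then there are a real number $c$, smooth projective connected curves $C_i$, and morphisms $f_i\colon C_i\to X$ with $f_i(C_i)\not\subset \Delta$, such that
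\[
d_i:=\deg_{C_i}f_i^\ast L\longrightarrow\infty\qquad\text{and}\qquad \genus(C_i)\leq c\,(\log d_i)^2 .
\]
\end{theorem}

\subsection{Higher dimensions and the arithmetic setting}
Applied to the fibres of the Iitaka fibration, Theorem \ref{thm:II} gives the following result.

\begin{theorem}[Main Result, III]\label{thm:III}
If $X$ is a pseudo-algebraically hyperbolic projective integral variety over $k$ with Kodaira dimension $\kappa(X)\geq \dim X-3$, then $X$ is of general type.
\end{theorem}

The arithmetic counterpart of the genus is the discriminant. For an algebraic point $P$ of a variety over a number field $K$, put $d(P)=\log|\mathrm{disc}\,K(P)|/[K(P):\QQ]$. Our last result says that a height bound of Vojta's type forces a threefold to be of general type.

\begin{theorem}[Main Result, IV]\label{thm:IV}
Let $X$ be a geometrically integral projective threefold over a number field $K$, and let $h_L$ be a height attached to an ample line bundle $L$. Suppose that there are a closed subset $\Delta\subsetneq X$ and real numbers $\alpha, c_1,c_2,\ldots$ such that
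\[
h_L(P)\leq\alpha\, d(P)+c_{[K(P):K]}
\]
for all $P\in X(\overline{K})\setminus\Delta$. Then $X$ is of general type.
\end{theorem}

\subsection{Ingredients of the proofs}
On a Calabi-Yau threefold, stable maps of any genus and degree have expected dimension zero. Hence a stable map to the reduction modulo $p$ lifts to characteristic zero as soon as it is isolated. We start with a general linear section $B\not\subset\Delta$ and compose it with Frobenius. This multiplies the degree by $p$ and preserves the genus, but the resulting map is not isolated.

We isolate it by attaching rigid curves at a bounded number of points (Section \ref{section:isolate}). The inseparable component has zero differential, so that, to first order, it does not perturb the attached curves. This reduces the problem to the vanishing of the sections of one vector bundle on $B$ of Euler characteristic zero.

The attaching points must avoid about $p$ bad points, so the rigid curves have to depend on $p$, while their genus must be small compared to $p$. We build them from linear sections. A nodal union of such curves behaves like a framework of bars: it is rigid if its incidence conditions are independent and allow no motion (Section \ref{section:rigid}). Encoding addition by incidences, and using repeated halving, we place any sufficiently general $\FF_p$-rational linear section in a rigid framework with $O(\log p)$ members (Section \ref{section:log}).

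Several of these ideas have well-known sources. Raising the degree by Frobenius is due to Mori \cite{Mori}. Lifting rigid stable maps by a dimension count, and attaching curves to achieve rigidity, were used on K3 surfaces by Bogomolov-Hassett-Tschinkel \cite{BHT} and Li-Liedtke \cite{LL}. Our computation at a node is the usual one \cite[\S2]{GHS}. Encoding arithmetic by incidences goes back to von Staudt; see \cite{Vakil} for its use in deformation theory.

\subsection{Overview}
Finiteness properties of algebraically hyperbolic varieties were established in \cite{BKV, JKa, JX}. Algebraic hyperbolicity was excluded for hyperk\"ahler manifolds of Picard rank at least three in \cite{KV}. Rational curves have been constructed on many particular Calabi-Yau threefolds, such as general quintics \cite{Clemens} and those of large Picard rank \cite{HBW}.

In the analytic setting, the preprint \cite{OAIample} shows that a compact K\"ahler manifold without entire curves has ample canonical bundle. This does not produce algebraic curves. The preprints \cite{OAIVojta, GHX} concern the opposite direction of the conjectures, from general type to hyperbolicity. Granting \cite[Theorem~C]{OAIVojta}, Theorem \ref{thm:I} shows that a pseudo-algebraically hyperbolic threefold is pseudo-Mordellic. Our proofs use none of these preprints.

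Two limitations should be pointed out. In dimension $n\geq4$ the expected dimension $(n-3)(1-g)$ is negative for $g\geq 2$, and our method does not apply to Calabi-Yau $n$-folds. Also, the genus of our curves is unbounded, so we do not settle the analogue of Theorem \ref{thm:I} for pseudo-$1$-bounded or pseudo-Mordellic threefolds.

\begin{con}
The field $k$ is algebraically closed of characteristic zero. The Kodaira dimension of a singular variety is that of a resolution. We write $X^\circ$ for the smooth locus of $X$. A \emph{point}, \emph{line} or \emph{plane} of $\PP(V)$ is a subspace of $V$ of dimension one, two or three. References to \cite{JX} use the numbering of the arXiv version.
\end{con}

\section{Varieties with curves of small genus}
We say that a projective integral variety $X$ over $k$ \emph{has curves of small genus} if the conclusion of Theorem \ref{thm:II} holds for all $L$ and $\Delta$. Such a variety is not pseudo-algebraically hyperbolic. In this section we record the formal properties of this notion. For pseudo-groupless varieties we refer to \cite[\S3]{JX}; a variety in which the non-constant images of abelian varieties are dense is not pseudo-groupless.

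\begin{lemma}\label{lem:formal}
A projective integral variety $X$ over $k$ has curves of small genus in each of the following cases.
\begin{enumerate}
\item The variety $X$ is not pseudo-groupless.
\item There is a dominant generically finite map $X'\dashrightarrow X$, where $X'$ has curves of small genus.
\item The subvarieties of $X$ having curves of small genus are Zariski dense.
\item For some algebraically closed extension $k'$ of $k$, the variety $X_{k'}$ has curves of small genus.
\end{enumerate}
Moreover, it suffices to verify the definition for one ample line bundle.
\end{lemma}
\begin{proof}
In case (1), \cite[Corollary~5.6]{JX} shows that, for every $\Delta\subsetneq X$, some fixed curve admits morphisms to $X$ of unbounded degree which do not land in $\Delta$.

In case (2), resolve the map by a birational morphism $X''\to X'$, and let $L'$ be any ample line bundle on $X'$. The pull-back of $L$ to $X''$ is big, so $mL-L'$ is effective on $X''$ for some $m$. Thus $\deg L\geq \frac1m\deg L'$ on every curve not lying in a certain proper closed subset. This proves (2) and the last assertion.

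For (3), choose one of the subvarieties not contained in $\Delta$. For (4), spread out a morphism $C\to X_{k'}$ over a $k$-variety and specialize at a general point. This preserves the genus, the degree, and the condition $f(C)\not\subset\Delta$.
\end{proof}

\section{Rigid unions of linear sections}\label{section:rigid}
In this section we work over an algebraically closed field $\FF$ of any characteristic. We show that a set of linear sections which is held in place by its incidences gives rise to a rigid map from a nodal curve.

\begin{definition}\label{def:CY}
A \emph{polarized Calabi-Yau threefold} is a normal projective integral threefold $X$ with finitely many singular points, together with a nowhere vanishing $3$-form $\Omega$ on $X^\circ$ and a line bundle $\cO(1)$, such that
\begin{enumerate}
\item $\cO(1)$ is the $m$-th power of a very ample line bundle for some $m\geq2$, and
\item $H^1(X,\cO)=0$, and $H^i(X,\cO(-j))=0$ for $i,j\in\{1,2\}$.
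\end{enumerate}
We put $V=H^0(X,\cO(1))$, $N=\dim V-1$, and $\gamma=1+c_1(\cO(1))^3$.
\end{definition}

\subsection{Crossings}
A line or plane $\pi\subset V$ is \emph{good} if its zero scheme $X_\pi$ lies in $X^\circ$ and is smooth of dimension $3-\dim\pi$. By Bertini's theorem, the good lines and planes form dense open subsets of the Grassmannians. For a good line $\ell$, we write $C_\ell=X_\ell$, and we let $N_\ell$ be the normal bundle of this curve.

\begin{lemma}\label{lem:sections}
Let $\ell$ be a good line.
\begin{enumerate}
\item The curve $C_\ell$ is connected, of genus $\gamma$ and degree $\gamma-1$.
\item Sending a normal field $\nu$ to the map $a\mapsto da(\nu)$ identifies $H^0(C_\ell,N_\ell)$ with $\Hom(\ell,V/\ell)$.
\item If $\pi\supset\ell$ is a good plane, then every element of $V$ vanishing on $X_\pi$ lies in $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Koszul resolution $0\to\cO(-2)\to\ell\otimes\cO(-1)\to\mathcal{I}_{C_\ell}\to0$ and Definition \ref{def:CY}(2) give $H^0(\cO_{C_\ell})=\FF$ and $H^0(\cO_{C_\ell}(1))=V/\ell$. Since $N_\ell=\ell^\vee\otimes\cO_{C_\ell}(1)$ and $\omega_{C_\ell}\cong\cO_{C_\ell}(2)$, we obtain (1) and (2). For (3), note that a section of $\cO_{C_\ell}(1)$ with divisor $X_\pi$ is unique up to a scalar.
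\end{proof}

Let $\cL$ be a finite set of good lines, and put
\[
M(\cL)=\bigoplus_{\ell\in\cL}H^0(C_\ell,N_\ell)=\bigoplus_{\ell\in\cL}\Hom(\ell,V/\ell).
\]
A \emph{crossing} of $\cL$ is a triple $e=(\ell,\ell',x)$, where $\ell,\ell'\in\cL$ and the curves $C_\ell$ and $C_{\ell'}$ pass through $x$ with independent tangent vectors $t$ and $t'$. There are then $a\in\ell$ and $a'\in\ell'$, unique up to a common scalar, with $da(x)=da'(x)\neq0$. We attach to $e$ the linear form
\begin{equation}\label{eq:rho}
\rho_e(\varphi)=\big(\varphi_\ell(a)-\varphi_{\ell'}(a')\big)(x),\qquad \varphi\in M(\cL),
\end{equation}
defined up to a scalar. Viewing the $\varphi_\ell$ as normal fields, we can write it as
\begin{equation}\label{eq:rho2}
\rho_e(\varphi)=\Omega\big(t,\,t',\,\varphi_\ell(x)-\varphi_{\ell'}(x)\big).
\end{equation}
It vanishes precisely when the two curves continue to meet to first order.

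\begin{definition}
A \emph{flex} of $\cL$ is an element of $M(\cL)$ killed by $\rho_e$ for every crossing $e$. The set $\cL$ is \emph{rigid} if it has no non-zero flex.
\end{definition}

\subsection{Cutting a curve at a node}\label{section:cut}
We will use the following description twice. Let $A$ be a local Artinian $\FF$-algebra with residue field $\FF$ and maximal ideal $\mathfrak m$, and let $0\neq\eta\in\mathfrak m$ satisfy $\mathfrak m\eta=0$. Let $\cC$ be a deformation over $A$ of a nodal curve, and let $f\colon\cC\to X^\circ$ be a morphism. Consider a node which is not smoothed modulo $\eta$. Its complete local ring is $A[[x,y]]/(xy-\epsilon\eta)$ with $\epsilon\in\FF$. In formal coordinates on $X$ centred at the image of the node, we have
\[
f=w+P(x)+Q(y),\qquad w\in \mathfrak m^{\oplus 3},\quad P(0)=Q(0)=0 .
\]
Since $\eta^2=0$, on the two punctured branches the map is given by
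\begin{equation}\label{eq:node}
f=w+P(x)+\epsilon\eta\,\frac{Q'(0)}{x}\qquad\text{and}\qquad f=w+Q(y)+\epsilon\eta\,\frac{P'(0)}{y}.
\end{equation}
Gluing the formal discs $\Spec A[[x]]$ and $\Spec A[[y]]$ to the complement of the node gives a deformation of the partial normalization, with the two sections $x=0$ and $y=0$. We say that it is obtained by \emph{cutting} $\cC$ at the node.

\subsection{From rigid sets to rigid maps}
Many crossings may take place at one point of $C_\ell$. To separate them we pass to a cover with no additional normal fields.

\begin{lemma}\label{lem:cover}
Let $\ell$ be a good line, and let $n>3^{\gamma-1}\gamma!$ be a prime which is invertible in $\FF$. Then there is a connected \'etale cover $\Gamma_\ell\to C_\ell$ of degree $n$ with $H^0(\Gamma_\ell,N_\ell)=H^0(C_\ell,N_\ell)$.
\end{lemma}
\begin{proof}
Let $J$ be the Jacobian of $C_\ell$. Since $\cO(1)$ has degree $\gamma-1$, the set $T$ of $\zeta\in J$ with $H^0(\cO(1)\otimes\zeta)\neq0$ is a translate of the theta divisor. The divisor $3T$ is very ample, so the pull-backs under $[n]$ of the members of $|3T|$ through the origin have base locus $J[n]$. Hence $\gamma-1$ general such pull-backs meet $T$ in a finite set containing $T\cap J[n]$, and
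\[
\#(T\cap J[n])\leq(3n^2)^{\gamma-1}\gamma!<n^{2\gamma-1}.
\]
There are more than $n^{2\gamma-1}$ subgroups of order $n$ in $J$, so one of them has no non-zero element in $T$. Since $N_\ell\cong\cO(1)^{\oplus2}$, the associated cyclic cover is as required.
\end{proof}

Let $\Gamma$ be a projective nodal curve, possibly disconnected. We call $f\colon\Gamma\to X^\circ$ a \emph{rigid map} if it is unramified and the pair $(\Gamma,f)$ has no non-trivial first order deformation. Every deformation of a rigid map over a local Artinian $\FF$-algebra then has a unique trivialization.

\begin{proposition}\label{prop:rigidmap}
Let $\cL$ be a rigid set, and let $n\geq\dim M(\cL)$ be a prime as in Lemma \ref{lem:cover}. Then the covers $\Gamma_\ell$, for $\ell\in\cL$, can be glued to a curve $\Gamma$ with $\dim M(\cL)$ nodes such that the induced map $f\colon\Gamma\to X^\circ$ is rigid.
\end{proposition}
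\begin{proof}
Choose crossings $e$ whose forms $\rho_e$ are a basis of $M(\cL)^\vee$. For each such $e=(\ell,\ell',x)$, glue a point of $\Gamma_\ell$ over $x$ to a point of $\Gamma_{\ell'}$ over $x$. By the choice of $n$, no point need be used twice. The map $f$ is unramified, so its first order deformations are the sections of its locally free normal sheaf.

Such a deformation is determined by the rational normal fields $\nu_\ell$ which it induces on the curves $\Gamma_\ell$. Let $\epsilon_e$ be its parameter at the node $e=(\ell,\ell',x)$. By \eqref{eq:node}, the polar parts of $\nu_\ell$ and $\nu_{\ell'}$ at this node are simple poles with coefficients $\epsilon_e t'$ and $\epsilon_e t$, where $t=P'(0)$ and $t'=Q'(0)$ modulo $\eta$. Let $\varphi\in M(\cL)$. Apply the residue theorem to the rational $1$-form $\Omega(df,\nu_\ell,\varphi_\ell)$ on $\Gamma_\ell$, and sum over $\ell$. By \eqref{eq:rho2}, we get
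\[
\sum_e\epsilon_e\,\rho_e(\varphi)=0 .
\]
The $\rho_e$ are independent, so all $\epsilon_e$ vanish. Hence the $\nu_\ell$ are regular, and by Lemma \ref{lem:cover} they define an element $\nu\in M(\cL)$. The nodes persist in the deformation, so $\rho_e(\nu)=0$ for all the chosen $e$. These forms span $M(\cL)^\vee$, and we conclude that $\nu=0$.
\end{proof}

\section{Rigid sets of logarithmic size}\label{section:log}
In this section $k$ is \textbf{uncountable}, and $X$ is a non-uniruled polarized Calabi-Yau threefold over $k$. We construct small rigid sets on the reductions of $X$.

We spread out $X$, and any finite amount of additional data, over a finitely generated subring $R\subset k$, which we enlarge whenever needed. A \emph{reduction} is the base change along a homomorphism $R\to\FF_p$, and we put $\FF=\overline{\FF}_p$. We may assume that $V$ has a free model compatible with base change, and that every reduction is a polarized Calabi-Yau threefold over $\FF$. By inverting an integer, we may take $p$ as large as we wish. Constants implied by the notation $O(\cdot)$ do not depend on the reduction.

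\begin{proposition}\label{prop:log}
There is a non-zero polynomial $\Theta$ on $V\times V$ such that, for $R$ large enough, every reduction has the following property. If $(a_1,c_1),\ldots,(a_r,c_r)\in V(\FF_p)^2$ satisfy $\Theta(a_j,c_j)\neq0$, then the $\langle a_j,c_j\rangle$ are good lines, and they belong to a rigid set with $O((r+1)\log p)$ elements.
\end{proposition}

\subsection{Addition chains}
Since $k$ is uncountable, we can choose a basis $e_0,\ldots,e_N$ of $V$ such that every line and plane which is $\QQ$-rational in this basis is good. Put $V'=\langle e_1,\ldots,e_N\rangle$. The following definitions apply over $k$ and over $\FF$.

For independent $v,w\in V'$, let $S(v,w)$ be the set of points of $\PP(V)$ represented by
\[
e_0,\ldots,e_N,\qquad v,\quad w,\quad v+w,\qquad e_0+v,\quad e_0+w,\quad e_0+v+w .
\]
The pair $(v,w)$ is \emph{admissible} if all lines and planes spanned by points of $S(v,w)$ are good. In that case $\cL(v,w)$ denotes the set of these lines.

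An \emph{addition chain} is a finite set $\Sigma$ of admissible pairs, containing the pairs $(e_i,e_j)$ for $1\leq i<j\leq N$, which can be ordered so that each entry of each pair is either some $e_i$ or the sum of the entries of an earlier pair. We say that $\Sigma$ \emph{reaches} the vectors $v+w$ for $(v,w)\in\Sigma$, and we put $\cL(\Sigma)=\bigcup_{(v,w)\in\Sigma}\cL(v,w)$. A union of addition chains is an addition chain.

\begin{lemma}\label{lem:chain}
Let $\Sigma$ be an addition chain, and let $\varphi$ be a flex of $\cL(\Sigma)$. Then there is $\xi\in\End(V)$ such that $\varphi_\ell=\xi|_\ell \bmod\ell$ for all $\ell\in\cL(\Sigma)$.
\end{lemma}
\begin{proof}
Let $(v,w)\in\Sigma$, and let $a\in V$ represent a point of $S(v,w)$. For $\ell\in\cL(v,w)$ containing $a$, regard the class $\varphi_\ell(a)\in V/\ell$ as an affine line in $V/\langle a\rangle$. If $\ell$ and $\ell'$ are two such lines, then the plane $\pi=\ell+\ell'$ is good, and every point of $X_\pi$ gives a crossing. By \eqref{eq:rho} and Lemma \ref{lem:sections}(3), we have $\varphi_\ell(a)\equiv\varphi_{\ell'}(a)\bmod\pi$. Thus our affine lines meet pairwise. Their directions span $V/\langle a\rangle$, so they are not coplanar. Hence they have a unique common point $\dot a\in V/\langle a\rangle$. This \emph{velocity} is determined by the lines $\langle a,e_i\rangle$, so it does not depend on the pair $(v,w)$.

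Subtracting from $\varphi$ the element induced by $\xi\in\End(V)$ replaces $\dot a$ by $\dot a-\xi a$. We may thus arrange that $e_0,\ldots,e_N$ have velocity zero. The velocity of $e_0+e_i$ then lies along $\langle e_0,e_i\rangle$, and a diagonal $\xi$ makes it zero for all $i\geq1$. It remains to show that now $\varphi=0$.

Call a point stationary if its velocity is zero, and a line $\ell$ stationary if $\varphi_\ell=0$. Within $S(v,w)$, a line through two stationary points is stationary, and so is a point on two distinct stationary lines. Suppose that $v$, $w$, $e_0+v$ and $e_0+w$ are stationary. Since
\begin{align*}
\langle e_0+v+w\rangle&=\langle e_0+v,w\rangle\cap\langle e_0+w,v\rangle,\\
\langle v+w\rangle&=\langle v,w\rangle\cap\langle e_0,e_0+v+w\rangle,
\end{align*}
all points of $S(v,w)$ are stationary. By induction along $\Sigma$, every line of $\cL(\Sigma)$ is stationary, as required.
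\end{proof}

Over $k$, the admissible pairs form a constructible set containing all independent pairs of rational vectors. Hence there is a non-zero polynomial $\Phi$ on $V'\times V'$, say of degree $\delta\geq1$, such that $(v,w)$ is admissible whenever $\Phi(v,w)\neq0$. Let $\Psi(v)$ be a non-zero coefficient of the polynomial $w\mapsto\Phi(w,v-w)$. Enlarging $R$, we may assume that on every reduction the polynomials $\Phi$ and $\Psi$ are non-zero, and that $\Phi(v,w)\neq0$ still implies admissibility.

\begin{lemma}\label{lem:halving}
For $R$ large enough, every $v\in V'(\FF_p)$ with $\Psi(v)\neq0$ is reached by an addition chain with $O(\log p)$ elements.
\end{lemma}
\begin{proof}
Starting from $e_1+e_2$ and adding one basis vector at a time, we find an addition chain $\Sigma_0$ over $k$ which reaches all integer vectors in $[1,36\delta]^N$. We may assume that $\Sigma_0$ remains an addition chain on every reduction.

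Let $u\in\ZZ^N$ satisfy $\Psi(u)\neq0$ in $\FF_p$. The polynomial
\[
w\longmapsto\Phi(w,u-w)\,\Psi(w)\,\Psi(u-w)
\]
over $\FF_p$ is non-zero of degree at most $3\delta$. Therefore it is non-zero at some $w\in\ZZ^N$ with $|w-u/2|_\infty\leq2\delta$. Thus $u$ is the sum of an admissible pair, whose entries lie within $2\delta$ of $u/2$ and are not zeros of $\Psi$.

Represent $v$ by an integer vector in $[p,2p)^N$, and split it repeatedly in this way. The vectors obtained after $j$ rounds lie within $4\delta$ of $v/2^j$, so there are at most $(8\delta+1)^N$ distinct ones. Stop when $8\delta<p/2^j\leq16\delta$. All vectors of the last round are then reached by $\Sigma_0$, and we have used $O(\log p)$ pairs.
\end{proof}

\subsection{Removing the linear motions}
Incidences between lines of $\PP(V)$ cannot detect an endomorphism of $V$. For this we use crossings which depend on $X$.

\begin{proof}[Proof of Proposition \ref{prop:log}]
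For $a=a_0(e_0+v)$ and $c=c_0(e_0+w)$, with $v,w\in V'$, put
\[
\Theta(a,c)=(a_0c_0)^{2\delta+1}\,\Phi(v,w)\,\Psi(v)\,\Psi(w).
\]
This is a polynomial in $(a,c)$ divisible by $a_0c_0$. If $a,c\in V(\FF_p)$ and $\Theta(a,c)\neq0$, then by Lemma \ref{lem:halving} the pair $(v,w)$ lies in an addition chain with $O(\log p)$ elements. Moreover, $\langle a,c\rangle\in\cL(v,w)$.

Over $k$, consider the tuples $(x,h,a,c,c')$, where $x\in X^\circ$, the elements $h,a,c,c'\in V$ vanish at $x$, and $dh(x)=0$. They form a vector bundle over $X^\circ$. The two maps to $V\times V$ given by $(a,c)$ and $(a-h,c')$ are dominant. Hence there is a dense open set $U$ of tuples for which $\Theta(a,c)\Theta(a-h,c')\neq0$ and the differentials of $a,c,c'$ at $x$ are independent. A tuple in $U$ gives a crossing $(\langle a,c\rangle,\langle a-h,c'\rangle,x)$. By \eqref{eq:rho}, its linear form takes the value $(\xi h)(x)$ on the element induced by $\xi\in\End(V)$.

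Suppose that $(\xi h)(x)=0$ on $U$, and hence for all tuples. Then the vector field defined by $\xi$ on the ambient projective space is tangent to $X$. Since $X$ is not uniruled, its stabilizer in the projective linear group is finite, so $\xi$ is a scalar. Therefore finitely many tuples $(x_i,h_i,a_i^\ast,c_i^\ast,c_i')$ in $U$ suffice to force $\xi$ to be a scalar. We enlarge $R$ so that these tuples are defined over $R$ and keep all these properties on every reduction.

Now choose an addition chain $\Sigma$ with $O((r+1)\log p)$ elements such that $\cL(\Sigma)$ contains the lines $\langle a_j,c_j\rangle$, $\langle a_i^\ast,c_i^\ast\rangle$ and $\langle a_i^\ast-h_i,c_i'\rangle$. By Lemma \ref{lem:chain}, a flex of $\cL(\Sigma)$ is induced by some $\xi$. The crossings at the $x_i$ show that $\xi$ is a scalar, so the flex is zero.
\end{proof}

\section{Isolating an inseparable map}\label{section:isolate}
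In this section $X$ is a polarized Calabi-Yau threefold over $\FF=\overline{\FF}_p$ with $p\geq3$, and $B\subset X^\circ$ is the curve of a good line, with normal bundle $N_B$. Let $F\colon\tB\to B$ be the $\FF$-linear Frobenius morphism, so that $B=\tB^{(p)}$, and put $E=F^\ast(T_X|_B)$. For $b\in B$, we write $\tb$ for the point of $\tB$ over $b$. We give a criterion for $\tB\to X$ to become isolated once a rigid map is attached to it.

\subsection{The sheaf of a marking}
A \emph{marking} $D$ consists of distinct points $b_1,\ldots,b_r\in B$, together with one-dimensional subspaces $\tau_j\subset T_{b_j}X$ different from $T_{b_j}B$. We also write $D=\sum b_j$ and $\tD=\sum\tb_j$.

Let $x$ be a local coordinate at $\tb_j$, and let $t_j$ be a local section of $T_X|_B$ whose value at $b_j$ spans $\tau_j$. Let $E_D\subset E(\tD)$ be the subsheaf of sections which, at each $\tb_j$, have the form
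\begin{equation}\label{eq:ED}
(\alpha x^{-1}+\beta)\,F^\ast t_j+(\text{a section of $E$ vanishing at $\tb_j$}),\qquad \alpha,\beta\in\FF .
\end{equation}
This does not depend on $x$ or $t_j$, since $F$ has ramification index $p$. Pull-back of sections embeds $T_B(-D)$ in $F_\ast E_D$, and we define
\[
\cQ_D=F_\ast E_D\big/T_B(-D).
\]
Since $\deg E=0$ and $E_D/E(-\tD)$ has length $2r$, both $E_D$ and $T_B(-D)$ have Euler characteristic $3(1-\gamma)-r$. Hence
\[
\chi(\cQ_D)=0.
\]
Since $\tau_j\neq T_{b_j}B$, a section of $E_D$ which is generically a section of $F^\ast T_B$ is regular and vanishes along $\tD$. In particular, $\cQ_D$ is torsion free.

\begin{lemma}\label{lem:bounded}
If $T_X|_B$ is semistable, then every line subbundle of $E$ has degree at most $4\gamma-4$, and $h^0(\cQ_\emptyset)\leq15\gamma$.
\end{lemma}
\begin{proof}
We recall the argument of \cite{SB}. A proper non-zero step $E_i$ of the Harder-Narasimhan filtration of $E$ is not stable under the canonical connection, since otherwise it would descend to a destabilizing subbundle of $T_X|_B$. Hence there is a non-zero linear map $E_i\to(E/E_i)\otimes\omega_{\tB}$, and consecutive slopes differ by at most $2\gamma-2$. As $E$ has rank three and degree zero, all slopes are at most $4\gamma-4$. Thus $h^0(E)\leq3(4\gamma-3)$, and $h^0(\cQ_\emptyset)\leq h^0(E)+h^1(T_B)\leq15\gamma$.
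\end{proof}

\begin{lemma}\label{lem:drop}
Suppose that $H^0(\cQ_D)\neq0$. Then there are non-zero sections
\[
s\in H^0\big(\tB,(F^\ast N_B)(\tD)\big)\qquad\text{and}\qquad\lambda\in H^0\big(\tB,E^\vee\otimes\omega_{\tB}(\tD)\big)
\]
with the following property. Let $D'$ be a marking obtained by adding a pair $(b,\tau)$ to $D$. If $s(\tb)$ does not lie in the image of $\tau$, and $\lambda(\tb)$ does not vanish on $\tau$, then $h^0(\cQ_{D'})<h^0(\cQ_D)$.
\end{lemma}
\begin{proof}
Let $0\neq\sigma\in H^0(\cQ_D)$, and let $s$ be its image in $(F^\ast N_B)(\tD)$. If $s=0$, then $\sigma$ is a section of $F_\ast F^\ast T_B/T_B$. The canonical connection embeds this sheaf in $F_\ast(F^\ast T_B\otimes\omega_{\tB})$, which has no sections for degree reasons. Hence $s\neq0$.

Since $\chi(\cQ_D)=0$, the quotient $H^1(\cQ_D)$ of $H^1(E_D)$ is non-zero. By Serre duality on $\tB$, a non-zero linear form on it is given by a non-zero map $\lambda\colon E_D\to\omega_{\tB}$. We restrict $\lambda$ to $E(-\tD)$.

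Let $(b,\tau)$ be as in the statement, and let $x$ and $t$ be as in \eqref{eq:ED}. Let $E^+$ be obtained from $E_D$ by adjoining $x^{-1}F^\ast t$ at $\tb$, and put $\cQ^+=F_\ast E^+/T_B(-D)$. Then $\cQ^+/\cQ_D$ has length one. Its connecting map to $H^1(\cQ_D)$ is non-zero, because $\lambda(x^{-1}F^\ast t)$ has a non-zero residue at $\tb$. Hence $H^0(\cQ^+)=H^0(\cQ_D)$.

The torsion free sheaf $\cQ_{D'}$ is a subsheaf of $\cQ^+$. If a section of $\cQ_{D'}$ has regular image in $F^\ast N_B$ at $\tb$, then by \eqref{eq:ED} the value of this image lies in the image of $\tau$. So $H^0(\cQ_{D'})$ is a subspace of $H^0(\cQ_D)$ which does not contain $\sigma$.
\end{proof}

\subsection{An isolation criterion}
Let $\Gamma\to X^\circ$ be a rigid map. Let $y_1,\ldots,y_r$ be smooth points of $\Gamma$ such that $y_j$ maps to $b_j$ with tangent direction $\tau_j$. Let $C$ be the nodal curve obtained from $\tB$ and $\Gamma$ by gluing $\tb_j$ to $y_j$ for all $j$, and let $f\colon C\to X^\circ$ be the induced map.

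\begin{proposition}\label{prop:isolated}
If $H^0(\cQ_D)=0$, then every formal deformation of $(C,f)$ over $\FF[[z]]$ is trivial.
\end{proposition}
\begin{proof}
There are non-trivial infinitesimal deformations, which we describe first. Let $\cB$ be a deformation of the pointed curve $(\tB,\tb_1,\ldots,\tb_r)$ over a local Artinian $\FF$-algebra. Suppose that its Frobenius twist $\cB^{(p)}$ is the trivial deformation of $(B,b_1,\ldots,b_r)$, and let $\theta\colon\cB^{(p)}\to B$ be the projection. Map $\cB$ to $X$ by the relative Frobenius followed by $\theta$, and glue it to the constant family $\Gamma$ along the constant sections $y_j$. We call the resulting deformation of $(C,f)$ \emph{standard}.

We claim that a deformation over $\FF[[z]]$ is standard modulo $z^n$ for every $n\geq 1$. This is clear for $n=1$. Assume it for $n$, put $A=\FF[z]/(z^{n+1})$ and $\eta=z^n$, and let $(\cC,f)$ be the deformation over $A$. Cut $\cC$ at the $r$ attaching nodes as in Section \ref{section:cut}, with $x$ the coordinate on the side of $\tB$. We obtain pointed deformations $\cB$ of $\tB$ and $\Gamma_A$ of $\Gamma$, as well as data $\epsilon_j,w_j,P_j,Q_j$ at each node.

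\emph{The rigid side.} Modulo $\eta$, the series $P_j$ is a series in $x^p$, so $\eta P_j'(0)=0$. By \eqref{eq:node}, the map $f$ extends to a morphism $\Gamma_A\to X^\circ$ which sends the $j$-th section to $w_j$. By rigidity, this morphism is the constant deformation of $\Gamma\to X^\circ$. The sections are constant modulo $\eta$, so that
\begin{equation}\label{eq:w}
w_j\in\eta\,\tau_j .
\end{equation}

\emph{The inseparable side.} Let $F_A\colon\cB\to\cB^{(p)}$ be the relative Frobenius. Cover $B$ by affine opens $U_i$. Over $U_i$, lift the projection $\theta$, which is given modulo $\eta$, to a morphism $\theta_i\colon\cB^{(p)}|_{U_i}\to B$ sending each marked section to the corresponding point $b_j$. Away from $\tD$, the maps $f$ and $\theta_i\circ F_A$ agree modulo $\eta$. Their difference is $\eta\sigma_i$, where $\sigma_i$ is a section of $E$ over $F^{-1}(U_i)\setminus\tD$.

In our coordinates at $\tb_j$, both $P_j(x)$ and $\theta_i\circ F_A$ vanish at $x=0$. Hence \eqref{eq:node} gives
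\begin{equation}\label{eq:sigma}
\sigma_i=\epsilon_j\,\frac{Q_j'(0)}{x}+\frac{w_j}{\eta}+O(x)
\end{equation}
in the frame of $E$ pulled back from the coordinate vector fields. Here $Q_j'(0)$ is taken modulo $z$, and it spans $\tau_j$. Together with \eqref{eq:w}, this shows that $\sigma_i$ is a section of $E_D$. On an overlap, $\theta_i$ and $\theta_{i'}$ differ by $\eta$ times a section of $T_B(-D)$, and $\sigma_{i'}-\sigma_i$ is the pull-back of that section. Thus the $\sigma_i$ define a global section of $\cQ_D$.

This section is zero by assumption, so each $\sigma_i$ is the pull-back of a section of $T_B(-D)$. By \eqref{eq:sigma}, we get $\epsilon_j=0$ and $w_j=0$. That is, the attaching nodes are not smoothed, and the sections of $\Gamma_A$ are constant. Correcting the $\theta_i$, we may assume that all $\sigma_i$ vanish. Then the $\theta_i$ glue to a trivialization $\theta$ of the pointed curve $\cB^{(p)}$, and $f=\theta\circ F_A$ on $\cB$. This proves the claim.

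The pointed curves $\cB$ now form a formal deformation over $\FF[[z]]$. Let $u_i(z)\in z\FF[[z]]$ be its coordinates in the universal deformation space. The coordinates of its Frobenius twist are the $u_i(z)^p$, and this twist is trivial. Hence all $u_i(z)$ vanish, and the deformation of $(C,f)$ is trivial.
\end{proof}

\section{Curves on Calabi-Yau threefolds}
In this section we combine the previous results with the following lifting criterion.

\begin{lemma}\label{lem:lift}
Let $W$ be the ring of Witt vectors of $\FF=\overline{\FF}_p$, and let $\mathcal Y$ be a smooth quasi-projective $W$-scheme of relative dimension three with trivial relative canonical bundle. Let $C$ be a stable curve over $\FF$, and let $f\colon C\to\mathcal Y_\FF$ be a morphism. If every formal deformation of $(C,f)$ over $\FF[[z]]$ is trivial, then $(C,f)$ lifts to a discrete valuation ring which is finite and flat over $W$.
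\end{lemma}
\begin{proof}
Let $g$ be the genus of $C$, and let $\cC\to S=\Spec W[[u_1,\ldots,u_{3g-3}]]$ be its universal deformation \cite{DM}. Let $\Lambda$ be the complete local ring of $\underline{\Hom}_S(\cC,\mathcal Y_S)$ at $f$. By Mori's estimate \cite[Theorem~II.1.7]{Kollar}, we have
\[
\dim\Lambda\geq\chi(C,f^\ast T_{\mathcal Y/W})+\dim S=3(1-g)+(3g-2)=1.
\]
By assumption, every local $\FF$-homomorphism $\Lambda/p\to\FF[[z]]$ factors through $\FF$, so $\Lambda/p$ is Artinian. Hence $\Lambda$ is finite over $W$, and it has a minimal prime not containing $p$. The normalization of the quotient by this prime is the required ring.
\end{proof}

\begin{theorem}\label{thm:CY}
Assume that $k$ is \textbf{uncountable}. Let $X$ be a projective integral threefold over $k$ with terminal singularities, $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. Then $X$ has curves of small genus.
\end{theorem}
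\begin{proof}
Let $\Delta\subsetneq X$ be closed.

\emph{Step 1: choices in characteristic zero.} The threefold $X$ is Cohen-Macaulay, has finitely many singular points, and is not uniruled. By Miyaoka's generic semipositivity theorem \cite{Miyaoka}, the torsion free quotients of $\Omega^1_X$ have non-negative degree for any polarization. As $\omega_X$ is trivial, $T_X$ is slope semistable. Let $\cO(1)$ be a large power of a very ample line bundle. Then $X$ is a polarized Calabi-Yau threefold by Serre duality and Serre vanishing. By Flenner's restriction theorem \cite{Flenner}, the bundle $T_X|_{C_\ell}$ is semistable for a general line $\ell$.

Let $\Theta$ be as in Proposition \ref{prop:log}. Choose general $a^{(1)},a^{(2)}\in V$, and put $a^{(3)}=a^{(1)}+a^{(2)}$. Let $B$ be the curve of the good line $\langle a^{(1)},a^{(2)}\rangle$. Then $B\not\subset\Delta$, the bundle $T_X|_B$ is semistable, and the polynomials $\Theta(a^{(i)},\cdot)$ are non-zero.

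For distinct $b,b'\in B$, let $V_{b,b'}\subset V$ be the space of sections vanishing at both points. These spaces form a vector bundle over the complement of the diagonal, whose total space dominates $V$. Hence there is a hypersurface section $Z$ of $B\times B$, containing the diagonal, such that no $\Theta(a^{(i)},\cdot)$ vanishes identically on $V_{b,b'}$ for $(b,b')\notin Z$.

We enlarge $R$ so that all these data are defined over $R$, so that their properties hold on every reduction, and so that $R$ is smooth over $\ZZ$. There are homomorphisms $R\to\FF_p$ for infinitely many $p$: specialize $R$ to a number field and take completely split primes. Fix one, with $p$ large.

\emph{Step 2: the marking.} We construct, on the reduction, a marking $D=\{(b_j,\tau_j)\}$ with $r\leq15\gamma$ points and $H^0(\cQ_D)=0$. Moreover, we arrange that $\tau_j$ is the tangent line at $b_j$ to the curve of $\ell_j=\langle a_j,c_j\rangle$, where $a_j,c_j\in V(\FF_p)$ and $\Theta(a_j,c_j)\neq0$. By Lemma \ref{lem:bounded}, it suffices to show that, if $D$ has at most $15\gamma$ points and $h^0(\cQ_D)>0$, then we can lower $h^0(\cQ_D)$ by adding one such pair.

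Let $s$ and $\lambda$ be as in Lemma \ref{lem:drop}. The three differentials $da^{(i)}$ are pairwise independent along $B$. At most one of them kills $s$, and at most one is generically proportional to $\lambda$. So there is $a\in\{a^{(1)},a^{(2)},a^{(3)}\}$ for which $da(s)$ and $\lambda\wedge da$ are both non-zero. These are sections of
\[
(F^\ast\cO(1))(\tD)\qquad\text{and}\qquad \textstyle\bigwedge^2E^\vee\otimes F^\ast\cO(1)\otimes\omega_{\tB}(\tD).
\]
Since $\bigwedge^2E^\vee\cong E$, Lemma \ref{lem:bounded} shows that they have $O(p)$ zeros.

For $b\in B(\FF_{p^2})$, let $b'$ be its conjugate over $\FF_p$. The graph of the Frobenius endomorphism of $B$ is irreducible of degree $(p+1)(\gamma-1)$. For large $p$ it is not contained in $Z$, so $(b,b')\in Z$ for only $O(p)$ points $b$. By Weil's bound, $\#B(\FF_{p^2})\geq p^2+1-2\gamma p$. Hence we can choose $b\in B(\FF_{p^2})$ outside $D$ such that $(b,b')\notin Z$, and such that neither $da(s)$ nor $\lambda\wedge da$ vanishes at $\tb$.

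Inside the plane $\ker da(b)\subset T_bX$, let $t_1$ span $T_bB$ and let $t_2$ span the kernel of $\lambda(\tb)$. By Definition \ref{def:CY}(1), the map $c\mapsto dc(b)$ from $V_{b,b'}$ to the cotangent space is surjective. Therefore
\[
c\longmapsto\Theta(a,c)\cdot dc(t_1)\cdot dc(t_2)
\]
is a non-zero polynomial of bounded degree on $V_{b,b'}$. This space is defined over $\FF_p$, so for large $p$ the polynomial is non-zero at some $c\in V_{b,b'}(\FF_p)$. The curve of $\langle a,c\rangle$ passes through $b$, and its tangent line $\tau\subset\ker da(b)$ contains neither $t_1$ nor $t_2$. Thus $(b,\tau)$ satisfies the conditions of Lemma \ref{lem:drop}, as required.

\emph{Step 3: an isolated map.} By Proposition \ref{prop:log}, the lines $\ell_1,\ldots,\ell_r$ lie in a rigid set $\cL$ with $O(\log p)$ elements. Choose a prime $n=O(\log p)$ larger than $3^{\gamma-1}\gamma!$ and $\dim M(\cL)$; then $n\neq p$. Let $\Gamma\to X^\circ_\FF$ be the rigid map of Proposition \ref{prop:rigidmap}. Since $n$ exceeds the number of nodes, $\Gamma_{\ell_j}$ has a point $y_j$ over $b_j$ which is smooth on $\Gamma$.

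Glue $\tb_j$ to $y_j$ for all $j$, and discard the connected components of $\Gamma$ which contain no $y_j$. We obtain a map $f\colon C\to X_\FF^\circ$ from a connected nodal curve. All components of $C$ have genus at least two, so $C$ is stable. It has $O(\log p)$ nodes and $O(\log p)$ components, each of genus at most $n(\gamma-1)+1$. Its arithmetic genus $g$ is therefore $O((\log p)^2)$. By Proposition \ref{prop:isolated}, every formal deformation of $(C,f)$ over $\FF[[z]]$ is trivial.

\emph{Step 4: lifting.} Since $R$ is smooth over $\ZZ$, the map $R\to\FF_p$ lifts to an \emph{injective} homomorphism $R\to\ZZ_p\subset W$. Indeed, send a system of \'etale coordinates to algebraically independent $p$-adic integers in the given residue classes, and apply Hensel's lemma. By Lemma \ref{lem:lift}, applied to the smooth locus of $X_W$, the map $f$ lifts to a family $\cC\to X_W$ over a discrete valuation ring of characteristic zero.

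After a finite base change, the components of the generic fibre of $\cC$ are geometrically irreducible. Choose one whose closure contains $\tB$, and let $C'$ be its normalization. Then
\[
\genus(C')\leq g=O((\log p)^2)\qquad\text{and}\qquad\deg_{C'}\cO(1)\geq\deg_{\tB}F^\ast\cO(1)\geq p .
\]
The image of $C'$ does not lie in $\Delta$, because the reduction of $B$ does not lie in the reduction of $\Delta$. Since $R\to W$ is injective, $C'$ is defined over an extension of the fraction field of $R$. Specializing as in the proof of Lemma \ref{lem:formal}(4), we obtain a curve over $k$ with the same properties. We conclude by letting $p$ tend to infinity.
\end{proof}

\section{Pseudo-algebraically hyperbolic threefolds}
We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:II}]
By Lemma \ref{lem:formal}, we may assume that $k$ is uncountable and that $X$ is smooth. A curve or surface which is not of general type is not pseudo-groupless \cite[Lemma~3.23]{JX}, so Lemma \ref{lem:formal}(1) applies. Now let $\dim X=3$. We use the minimal model program and the abundance theorem for threefolds \cite{KM, Flips}.

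If $\kappa(X)=-\infty$, then $X$ is uniruled, hence not pseudo-groupless. If $\kappa(X)\in\{1,2\}$, then the very general fibres of the Iitaka fibration are surfaces or curves of Kodaira dimension zero, and we conclude by Lemma \ref{lem:formal}(2) and (3).

If $\kappa(X)=0$, then $X$ has a terminal minimal model with torsion canonical class. Its index one cover $X'$ is terminal and satisfies $\omega_{X'}\cong\cO_{X'}$. By Lemma \ref{lem:formal}(2), it suffices to treat $X'$. If $H^1(X',\cO)=0$, this is Theorem \ref{thm:CY}. Otherwise, by Kawamata's theorem \cite[Theorem~8.3]{Kawamata}, a finite \'etale cover of $X'$ is the product of a variety and a positive-dimensional abelian variety. Then Lemma \ref{lem:formal}(1) and (2) apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:I}]
If $X$ is not of general type, then for every $\Delta$ the curves of Theorem \ref{thm:II} satisfy $\genus(C_i)/d_i\to0$. Hence $X$ is not pseudo-algebraically hyperbolic.
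\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:III}]
Suppose that $X$ is not of general type. Over an uncountable algebraically closed extension of $k$, the very general fibres of the Iitaka fibration of a suitable smooth model have Kodaira dimension zero and dimension one, two or three. By Theorem \ref{thm:II} and Lemma \ref{lem:formal}, the variety $X$ has curves of small genus. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IV}]
We may assume that $\alpha>0$. Let $C$ be a smooth projective connected curve of genus $g$ over $\overline K$, and let $f\colon C\to X_{\overline K}$ be a morphism of degree $e=\deg_Cf^\ast L$ with $f(C)\not\subset\Delta$. By Theorem \ref{thm:I}, it suffices to show that $e\leq4\alpha g$.

Choose a non-constant function $t$ on $C$ of degree $q\leq g+1$, and a number field $K'\supset K$ over which $C$, $f$ and $t$ are defined. The integral closure of $K'[t]$ in $K'(C)$ has a basis consisting of elements integral over $\cO_{K'}[t]$. By the Riemann-Hurwitz formula, the discriminant of this basis is a polynomial of degree at most $2g-2+2q\leq4g$.

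By Hilbert's irreducibility theorem, there are infinitely many integers $m$ for which the fibre $t=m$ is a single closed point $P_m$ of degree $q$ over $K'$. Specializing the basis, and comparing heights on $C$, we find
\[
d(f(P_m))\leq\frac{4g}{q}\log|m|+O(1),\qquad h_L(f(P_m))=\Big(\frac eq+o(1)\Big)\log|m| .
\]
The points $f(P_m)$ have bounded degree, and they lie outside $\Delta$ for large $|m|$. Letting $|m|$ tend to infinity in the assumed inequality gives $e\leq4\alpha g$.
\end{proof}

\end{document}
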